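\documentclass[a4paper]{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{prp}[lma]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{pgr}[lma]{}
\numberwithin{equation}{section}

\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\Bdd}{\mathcal{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ran}{\mathsf{r}}
\newcommand{\sou}{\mathsf{s}}
\newcommand{\Fp}{F^p_\lambda}
\newcommand{\Fps}{F^{p,*}_\lambda}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ind}{Ind}

\title[Wiener's lemma for groups and groupoids]{Wiener's lemma for pseudofunction algebras of groups and \'etale groupoids}
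\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the discrete groups $G$ for which $\ell^1(G)$ is Hermitian: they are the groups without ICC quotients. In particular, a finitely generated group satisfies Wiener's lemma if and only if it is virtually nilpotent. We also solve the corresponding problem for the $I$-norm algebra and the symmetrized $p$-pseudofunction algebras of a second countable, Hausdorff, \'etale groupoid.

By a separate argument, we prove that a discrete group, or more generally a Hausdorff, ample groupoid, is quasi-Hermitian if and only if it has subexponential growth.
\end{abstract}

\maketitle

\section{Introduction}

Wiener's lemma states that the reciprocal of a nowhere vanishing, absolutely convergent Fourier series is again absolutely convergent. Equivalently, an element of $\ell^1(\ZZ)$ that is invertible as a convolution operator on $\ell^2(\ZZ)$ has its inverse in $\ell^1(\ZZ)$. This statement makes sense for every discrete group $G$. When it holds, $\ell^1(G)$ is \emph{Hermitian}, meaning that its self-adjoint elements have real spectrum, and one then also calls $G$ Hermitian. The converse is true as well; see \cite{Ba,SW}.

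To determine the Hermitian groups is a classical problem of harmonic analysis. Hulanicki proved that groups with finite conjugacy classes and nilpotent groups are Hermitian \cite{H1,H2}. So are virtually nilpotent groups; see \cite{LP}, and \cite{Lo} for locally compact groups of polynomial growth. In the other direction, Jenkins showed that a Hermitian discrete group contains no free semigroup on two generators \cite{Je}, and Fountain, Ramsay and Williamson found a locally finite group that is not Hermitian \cite{FRW}. Samei and Wiersma \cite{SW} confirmed the long-standing conjecture that Hermitian groups are amenable. Their proof uses the symmetrized $p$-pseudofunction algebras $\Fps(G)$, which lie between $\ell^1(G)$ and $C^*_\lambda(G)$.

Our first result solves the problem for discrete groups. A group is \emph{ICC} if it is nontrivial and all of its nontrivial conjugacy classes are infinite. It is \emph{FC-hypercentral} if it has no ICC quotient.

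\begin{thmintro}[See Theorem~\ref{thm:groups}]\label{A}
Let $G$ be a discrete group, and let $p\in[1,\infty)\setminus\{2\}$. Then the following are equivalent:
\begin{enumerate}
\item $\ell^1(G)$ is Hermitian.
\item $\Fps(G)$ is Hermitian.
\item $\ell^1(G)\widehat\otimes B$ is Hermitian for every $\mathrm C^*$-algebra $B$.
\item $G$ is FC-hypercentral.
\end{enumerate}
In particular, a finitely generated group is Hermitian if and only if it is virtually nilpotent.
\end{thmintro}

Condition~(3), known as rigid symmetry, goes back to Leptin and Poguntke \cite{LP}. By a theorem of Frisch, Hartman, Tamuz and Vahidi Ferdowsi \cite{FHTV}, condition~(4) also characterizes the countable groups with the Choquet--Deny property.

For an \'etale groupoid $\calG$, the role of $\ell^1(G)$ is played by the $I$-norm completion $L^I(\calG)$ of $C_c(\calG)$. Gardella, Palmstr{\o}m and Thiel \cite{GPT} showed that a Hausdorff, ample groupoid is determined by the isometric isomorphism class of $L^I(\calG)$, or of $\Fps(\calG)$ for $p\neq2$. This raises the question of which features of $\calG$ correspond to the basic properties of these algebras. Austad and Ortega \cite{AO} introduced $\Fps(\calG)$ in order to study when $L^I(\calG)$ is Hermitian, and they obtained necessary conditions in terms of weak containment and isotropy. We give a characterization.

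\begin{thmintro}[See Theorem~\ref{thm:groupoids}]\label{B}
Let $\calG$ be a second countable, Hausdorff, \'etale groupoid, and let $p\in[1,\infty)\setminus\{2\}$. Then the following are equivalent:
\begin{enumerate}
\item $L^I(\calG)$ is Hermitian.
\item $\Fps(\calG)$ is Hermitian.
\item $\Fps(\calG)$ is spectrally invariant in $C^*_\lambda(\calG)$.
\item Every orbit of $\calG$ is discrete in the relative topology, and every isotropy group is FC-hypercentral.
\end{enumerate}
\end{thmintro}

Thus Wiener's lemma fails for every minimal groupoid of this kind with nondiscrete unit space, including those of irrational rotations and of UHF-algebras. For comparison, Tessera's proof \cite{Te} that the Schur algebra is not inverse-closed relies on a group of exponential growth.

One may also ask for real spectrum only on $C_c(\calG)$. Following \cite{SW,AO}, we call $\calG$ \emph{quasi-Hermitian} if every self-adjoint element of $C_c(\calG)$ has real spectrum in $L^I(\calG)$. It goes back to \cite{H1} that groups of subexponential growth have this property. The known obstructions were free subsemigroups \cite{Je}, a growth rate that is large compared with the number of generators \cite{Pa}, and nonamenability \cite{SW}. We show that exponential growth is always an obstruction.

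\begin{thmintro}[See Theorem~\ref{thm:formula} and Corollary~\ref{cor:quasi}]\label{C}
A Hausdorff, ample groupoid is quasi-Hermitian if and only if it has subexponential growth. In particular, if $G$ is a finitely generated group of exponential growth and $p\in[1,\infty)\setminus\{2\}$, then some self-adjoint element of $\CC G$ has nonreal spectrum on $\ell^p(G)$.
\end{thmintro}

To prove Theorem~\ref{C}, we use random convolution operators whose $\mathrm C^*$-norm is controlled by the norm of a random matrix. The coefficients of their powers are integer polynomials in the matrix entries. A nonzero integer polynomial has Mahler measure at least one, and this limits cancellation regardless of the relations in the groupoid.

The necessity of the conditions in Theorems~\ref{A} and~\ref{B} has a different source. The derivative of the resolvent $R=(1-f)^{-1}$ in the direction $y$ is $RyR$. In an ICC group, one can choose a group element $y$ for which the $\ell^p$-norm of $RyR$ is almost the square of that of $R$. By Cauchy's estimate, a small perturbation of $f$ then doubles the size of the resolvent, and a summable sequence of perturbations destroys invertibility. The relevant property of ICC groups appears in Willis's work on ultraprime group algebras \cite{Wi} and in the switching elements of \cite{FHTV}. For a nondiscrete orbit, a construction of Glimm \cite{Gl} provides a substitute.

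For sufficiency, we pass from the $\ell^p$-operator norm to the $\mathrm C^*$-norm through a family of norms indexed by normal subgroups, and we show that the spectral radius does not change. This combines localization over the center, as in \cite{BP,LP}, with transference \cite{CW}. We do not treat nondiscrete locally compact groups.

\section{Spectra of convolution operators}

In this section, we fix notation and reduce the questions above to estimates for spectral radii (Lemmas~\ref{lma:invariance} and~\ref{lma:interpolation}).

\begin{pgr}[Groupoids]
Throughout, $\calG$ is a locally compact, Hausdorff, \'etale groupoid with unit space $\calG^{(0)}$ and with range and source maps $\ran$ and $\sou$. For a unit $x$, we set $\calG_x=\sou^{-1}(x)$. The \emph{orbit} of $x$ is $\ran(\calG_x)$, and its \emph{isotropy group} is $\calG_x^x=\calG_x\cap\ran^{-1}(x)$. A \emph{bisection} is a set on which $\ran$ and $\sou$ are injective, and $\calG$ is \emph{ample} if the compact, open bisections form a basis. We regard a discrete group as an ample groupoid with one unit.
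\end{pgr}

\begin{pgr}[Pseudofunction algebras]
We follow \cite{AO,GPT}. The space $C_c(\calG)$ is a $*$-algebra under convolution, with $f^*(\gamma)=\overline{f(\gamma^{-1})}$. For $p\in[1,\infty)$, it acts on $\ell^p(\calG)=\bigoplus_x\ell^p(\calG_x)$ by $\lambda(f)\xi=f*\xi$. We write $\|f\|_p$ for the \emph{operator} norm of $\lambda(f)$, and $\|\xi\|_{\ell^p}$ for the norm of a vector. Set
\[
\|f\|_{p,*}=\max\{\|f\|_p,\|f^*\|_p\}
\quad\text{and}\quad
\|f\|_I=\|f\|_{1,*}.
\]
The completions of $C_c(\calG)$ in $\|\cdot\|_p$, $\|\cdot\|_{p,*}$ and $\|\cdot\|_I$ are $\Fp(\calG)$, $\Fps(\calG)$ and $L^I(\calG)$, and we have $F^2_\lambda(\calG)=C^*_\lambda(\calG)$. Note that $\|f\|_1=\sup_x\sum_{\gamma\in\calG_x}|f(\gamma)|$. The Riesz--Thorin theorem gives
\[
\|f\|_2\leq\|f\|_{p,*}\leq\|f\|_I.
\]
We keep the same symbols for continuous extensions of these norms. For $f\in L^I(\calG)$, we denote by $\spec_p(f)$ and $\rho_p(f)$ the spectrum and the spectral radius of $\lambda(f)$ on $\ell^p(\calG)$.

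If $p,q\in(1,\infty)$ are conjugate exponents, then $\Fps(\calG)=F^{q,*}_\lambda(\calG)$, and $\spec_q(f^*)$ is the complex conjugate of $\spec_p(f)$. It therefore suffices to prove our results for $p\in[1,2)$.
\end{pgr}

\begin{pgr}[Spectral invariance]
Let $A$ be a Banach algebra with a continuous homomorphism into a $\mathrm C^*$-algebra $C$. We say that $A$ is \emph{spectrally invariant} in $C$ if every element of $A$ has the same nonzero spectrum as its image. If the homomorphism preserves an involution, this implies that $A$ is Hermitian.

Homomorphisms do not enlarge the nonzero spectrum. Hence, if $f\in L^I(\calG)$ has real spectrum in $L^I(\calG)$ or in $\Fps(\calG)$, then $\spec_p(f)\subseteq\RR$.
\end{pgr}

The following is a standard variant of Hulanicki's lemma.

\begin{lma}\label{lma:invariance}
Let $A$ and $C$ be as above, and let $D\subseteq A$ be a subalgebra with dense image in $C$. Assume that the spectral radius in $A$ satisfies $\rho_A(c)\leq\|c\|_C$ for all $c\in D$. Then every element of $D$ has the same nonzero spectrum in $A$ and in $C$.
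\end{lma}
\begin{proof}
Adjoin units. Let $a\in D$ be such that $1-a$ is invertible over $C$. By density, there is $b\in D$ with $(1-a)(1-b)=1-c$ and $(1-b)(1-a)=1-c'$, where $c,c'\in D$ have norm less than one in $C$. Then $1-c$ and $1-c'$ are invertible over $A$, and hence so is $1-a$.
\end{proof}

The second half of the next proof is the spectral interpolation argument of Samei and Wiersma \cite{SW}.

\begin{lma}\label{lma:interpolation}
Let $1\leq p<s<2$, and let $f\in L^I(\calG)$ satisfy $\rho_s(f)>2\|f\|_2$. Then there is $z\in\TT$ such that the self-adjoint element $h=zf+\bar zf^*$ satisfies $\spec_p(h)\not\subseteq\RR$.
\end{lma}
\begin{proof}
The logarithm of the spectral radius of a holomorphic family of operators is subharmonic \cite{Ves}. Hence there is $w\in\TT$ with $\rho_s(f+wf^*)\geq\rho_s(f)$. Choose $z$ with $\bar z^2=w$. Then $\rho_s(h)>2\|f\|_2\geq\|h\|_2$, so there is $\zeta\in\spec_s(h)\setminus\spec_2(h)$.

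Write $1/s=(1-\theta)/p+\theta/2$ with $\theta\in(0,1)$. For a polynomial $P$, the Riesz--Thorin theorem applied to the powers of $P(\lambda(h))$ gives
\begin{equation}\label{eq:RT}
|P(\zeta)|\leq\Big(\max_{\spec_p(h)}|P|\Big)^{1-\theta}\Big(\max_{\spec_2(h)}|P|\Big)^{\theta}.
\end{equation}
Suppose that $\spec_p(h)$ is real, and let $J\subseteq\RR$ be a compact interval containing $\spec_p(h)$ and $\spec_2(h)$. By Mergelyan's theorem, the polynomials are dense in $C(J\cup\{\zeta\})$, so \eqref{eq:RT} holds for every continuous function on this set. A function that vanishes on $\spec_2(h)$ but not at $\zeta$ gives a contradiction.
\end{proof}

\section{Growth and spectral radii}

In this section, we compute the growth rate of an ample groupoid from the spectral radii of compactly supported functions (Theorem~\ref{thm:formula}), and we deduce Theorem~\ref{C}.

\begin{pgr}[Growth]
For a compact set $K\subseteq\calG$, put $\beta(K)=\sup_x|K\cap\calG_x|$. This number is finite, and $\beta(KL)\leq\beta(K)\beta(L)$. We say that $\calG$ has \emph{subexponential growth} if $\limsup_n\beta(K^n)^{1/n}\leq1$ for every compact set $K$. For a group, this means that all finitely generated subgroups have subexponential growth.

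Call a nonempty, compact, open set $S\subseteq\calG$ \emph{admissible} if $S=S^{-1}$ and $\sou(S)\subseteq S$. Its powers form an increasing sequence, and we set
\[
v(S)=\lim_n\tfrac1n\log\beta(S^n)=\inf_n\tfrac1n\log\beta(S^n).
\]
In an ample groupoid, every compact set is contained in an admissible set.
\end{pgr}

\begin{lma}\label{lma:colouring}
Let $\calG$ be ample, and let $K=K^{-1}$ be compact and open. Then $K$ is a disjoint union of $2\beta(K)$ compact, open bisections, some of which may be empty.
\end{lma}
\begin{proof}
Partition $K$ into compact, open bisections $C_1,\dots,C_l$. Successively for $j=1,\dots,l$, color each $\gamma\in C_j$ by the least positive integer that is not the color of an element of $C_1\cup\dots\cup C_{j-1}$ with the same source or the same range as $\gamma$. At most $2\beta(K)-2$ colors are excluded. Sources and ranges of compact, open sets are clopen, so the color classes remain compact and open at each step. They are bisections by construction.
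\end{proof}

\begin{pgr}[Two estimates on the torus]
All integrals are taken with respect to normalized Haar measure. If $P$ is a nonzero polynomial in $d$ variables with integer coefficients, then
\begin{equation}\label{eq:Mahler}
\int_{\TT^d}\log|P(z)|\,dz\geq0.
\end{equation}
Indeed, by Jensen's formula, the integral does not increase when $P$ is replaced by its leading coefficient with respect to the last variable. After $d$ steps one arrives at a nonzero integer.

Further, there is a constant $C$ such that the Euclidean operator norm of $N\times N$ matrices satisfies
\begin{equation}\label{eq:random}
\int_{\TT^{N\times N}}\|z\|\,dz\leq C\sqrt N
\end{equation}
for all $N$. This is the standard bound for matrices with independent, bounded, centered entries \cite[Theorem~4.4.5]{Ver}, applied to the real and imaginary parts.
\end{pgr}

\begin{thm}\label{thm:formula}
Let $\calG$ be a Hausdorff, ample groupoid, let $S\subseteq\calG$ be admissible, and let $p\in[1,2)$. Then
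\[
\lim_{n\to\infty}\frac1n\log\sup\Big\{\frac{\rho_p(f)}{\|f\|_2}: 0\neq f\in C_c(\calG),\ \supp(f)\subseteq S^n\Big\}
=\Big(\frac1p-\frac12\Big)v(S).
\]
\end{thm}
\begin{proof}
Write $v=v(S)$, and let $M_n$ denote the supremum in the statement. Let $f$ be supported in $S^n$. The restriction of $f^k$ to $\calG_x$ is $\lambda(f)^k\delta_x$. Applying the Cauchy--Schwarz inequality to this vector, and arguing in the same way for $f^*$, we get
\begin{equation}\label{eq:CS}
\|f^k\|_I\leq\beta(S^{nk})^{1/2}\|f\|_2^k.
\end{equation}
Thus $\rho_1(f)\leq e^{nv/2}\|f\|_2$, and interpolation gives $\log M_n\leq(\frac1p-\frac12)nv$.

For the lower bound, fix $m\geq2$. Given $n\geq m$, set
\[
R=\lfloor n/m\rfloor,\qquad K=S^R,\qquad N=2\beta(K).
\]
Let $b_1,\dots,b_N$ be the indicator functions of the bisections in a partition of $K$ as in Lemma~\ref{lma:colouring}. For $z\in\TT^{N\times N}$, define
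\[
f_z=\sum_{i_1,\dots,i_m=1}^N z_{i_1i_2}z_{i_2i_3}\cdots z_{i_{m-1}i_m}\,b_{i_1}b_{i_2}\cdots b_{i_m}.
\]
This function is supported in $K^m\subseteq S^n$.

\medskip
\textbf{Claim 1:} \emph{We have $\|f_z\|_2\leq N\|z\|^{m-1}$.}
The diagonal matrix $\Delta$ with entries $b_1,\dots,b_N$ is a contraction in $M_N(C^*_\lambda(\calG))$. If $u$ is the scalar column with all entries equal to one, then $f_z=u^*\Delta(z\Delta)^{m-1}u$. Since $\|u\|^2=N$, the claim follows.

\medskip
\textbf{Claim 2:} \emph{We have $\int\log\rho_p(f_z)\,dz\geq mRv/p$.}
Given $k\geq1$, choose a unit $x$ such that $E=K^{mk}\cap\calG_x$ has $\beta(K^{mk})\geq e^{kmRv}$ elements. For $\gamma\in E$, the value $f_z^k(\gamma)$ is a polynomial in the entries of $z$ with nonnegative integer coefficients. It is not the zero polynomial, because $\gamma$ is a product of $mk$ elements of $K$. By the inequality of arithmetic and geometric means,
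\[
\log\|f_z^k\|_p
\geq\frac1p\log\sum_{\gamma\in E}|f_z^k(\gamma)|^p
\geq\frac1p\log|E|+\frac1{|E|}\sum_{\gamma\in E}\log|f_z^k(\gamma)|.
\]
Using \eqref{eq:Mahler}, we obtain $\int\frac1k\log\|f_z^k\|_p\,dz\geq mRv/p$. As $k$ runs through the powers of two, the integrands are uniformly bounded above and decrease to $\log\rho_p(f_z)$. The claim follows by monotone convergence.

\medskip
By the two claims, \eqref{eq:random} and the concavity of the logarithm,
\[
\log M_n\geq\frac{mRv}{p}-\log N-(m-1)\log\big(C\sqrt N\big).
\]
As $n\to\infty$, we have $R/n\to1/m$ and $(\log N)/R\to v$. Hence
\[
\liminf_n\frac{\log M_n}{n}\geq\Big(\frac1p-\frac{m+1}{2m}\Big)v.
\]
Letting $m\to\infty$ completes the proof.
\end{proof}

\begin{cor}\label{cor:quasi}
Let $\calG$ be a Hausdorff, ample groupoid, and let $p\in[1,\infty)\setminus\{2\}$. Then the following are equivalent:
\begin{enumerate}
\item $\calG$ has subexponential growth.
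\item Every $f\in C_c(\calG)$ has the same nonzero spectrum in $L^I(\calG)$ and in $C^*_\lambda(\calG)$.
\item $\calG$ is quasi-Hermitian.
\item We have $\spec_p(h)\subseteq\RR$ for every self-adjoint $h\in C_c(\calG)$.
\end{enumerate}
\end{cor}
\begin{proof}
By \eqref{eq:CS} and Lemma~\ref{lma:invariance}, (1) implies (2). Clearly (2) implies (3), and (3) implies (4). If (1) fails, then $v(S)>0$ for some admissible set $S$. We may assume that $p<2$, and we fix $s\in(p,2)$. Theorem~\ref{thm:formula} provides $f\in C_c(\calG)$ with $\rho_s(f)>2\|f\|_2$. By Lemma~\ref{lma:interpolation}, (4) fails.
\end{proof}

\section{Obstructions to Wiener's lemma}

In this section, we give a general criterion for the existence of self-adjoint elements with nonreal spectrum (Proposition~\ref{prp:blowup}). We then verify it for groups with an ICC quotient (Proposition~\ref{prp:ICC}) and for groupoids with a nondiscrete orbit (Proposition~\ref{prp:orbit}).

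\begin{prp}\label{prp:blowup}
Let $1\leq p<s<2$. Let $X\subseteq L^I(\calG)$ be a closed subalgebra, and let $A$ be the closure of $\CC1+\lambda(X)$ in $\Bdd(\ell^s(\calG))$. Assume that there is a continuous seminorm $\nu$ on $A$ with the following properties:
\begin{enumerate}
\item For all $a$ in a dense subset of $A$, we have
\[
\sup\big\{\nu(a\lambda(y)a):y\in X,\ \|y\|_I\leq1\big\}\geq\nu(a)^2.
\]
\item The function $\nu\circ\lambda$ is unbounded on $\{h\in X:\|h\|_2\leq1\}$.
\end{enumerate}
Then some self-adjoint element of $L^I(\calG)$ has nonreal spectrum on $\ell^p(\calG)$.
\end{prp}
\begin{proof}
Both sides of the inequality in (1) are continuous in $a$, so it holds on all of $A$. By Lemma~\ref{lma:interpolation}, it suffices to find $f\in X$ with $\|f\|_2<\frac12$ and $\rho_s(f)\geq1$. Suppose that there is no such element. Then $R(f)=(1-\lambda(f))^{-1}$ exists in $A$ for all $f\in X$ with $\|f\|_2<\frac12$.

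Let $f,y\in X$ and $\varepsilon>0$ satisfy $\|f\|_2+\varepsilon\|y\|_2<\frac12$. The map $w\mapsto R(f+wy)$ is holomorphic near the disc $|w|\leq\varepsilon$, and its derivative at zero is $R(f)\lambda(y)R(f)$. Cauchy's formula gives
\begin{equation}\label{eq:Cauchy}
\max_{|w|=\varepsilon}\nu\big(R(f+wy)\big)\geq\varepsilon\,\nu\big(R(f)\lambda(y)R(f)\big).
\end{equation}

We construct $f_0,f_1,\ldots\in X$ such that
\[
\nu(R(f_k))\geq2^{k+5},\qquad
\|f_k\|_2\leq\tfrac38-2^{-k-2},\qquad
\|f_{k+1}-f_k\|_I\leq2^{-k-3}.
\]
By (2), there is $h\in X$ with $\|h\|_2\leq\frac18$ and $\nu(\lambda(h))\geq2^5$. Applying \eqref{eq:Cauchy} with $f=0$, $y=h$ and $\varepsilon=1$, we find $f_0\in\TT h$. Given $f_k$, use (1) to choose $y\in X$ with $\|y\|_I\leq1$ and
\[
\nu\big(R(f_k)\lambda(y)R(f_k)\big)\geq2^{2k+9}.
\]
Then \eqref{eq:Cauchy} with $\varepsilon=2^{-k-3}$ provides $f_{k+1}=f_k+wy$.

The sequence $(f_k)_k$ converges in $X$ to an element $f$ with $\|f\|_2\leq\frac38$. Inversion is continuous, so $\nu(R(f_k))$ converges to $\nu(R(f))<\infty$. This is a contradiction.
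\end{proof}

\begin{pgr}[ICC quotients]\label{pgr:ICC}
Let $Q$ be a nontrivial group that is not ICC. A nontrivial finite conjugacy class generates a finitely generated normal subgroup $D$ whose centralizer has finite index in $Q$. The center of $D$ has finite index in $D$. Taking either $D$ or its center, we see that $Q$ has a nontrivial normal subgroup $Z$ that is finite, or is finitely generated and abelian with centralizer of finite index in $Q$.

In particular, the quotient of a group by its largest amenable normal subgroup is trivial or ICC. It follows that FC-hypercentral groups are amenable, and that every other group has an ICC quotient with amenable kernel.
\end{pgr}

\begin{prp}\label{prp:ICC}
Let $G$ be a discrete group with an ICC quotient, and let $p\in[1,2)$. Then some self-adjoint element of $\ell^1(G)$ has nonreal spectrum on $\ell^p(G)$.
\end{prp}
\begin{proof}
Let $Q=G/N$ be an ICC quotient with $N$ amenable, and write $a\mapsto\bar a$ for the induced homomorphism $\CC G\to\CC Q$. Fix $s\in(p,2)$, and set $\nu(a)=\|\bar a\|_{\ell^s}$. If $(\xi_i)_i$ is a net of almost invariant unit vectors in $\ell^s(N)$, then $\|a*\xi_i\|_{\ell^s}\to\nu(a)$, as one sees by splitting $a$ along the cosets of $N$. Thus $\nu(a)\leq\|a\|_s$, and $\nu$ extends continuously to $A=F^s_\lambda(G)$. We verify the conditions of Proposition~\ref{prp:blowup} for $X=\ell^1(G)$.

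(1) Let $a\in\CC G$, and let $F$ be the support of $\bar a$. Suppose that $q\in Q$ is such that the map $(t,u)\mapsto tqu$ is not injective on $F\times F$. Then $q^{-1}bq=c$ for some $b\in F^{-1}F\setminus\{1\}$ and $c\in FF^{-1}$. For fixed $b$ and $c$, the solutions $q$ lie in one coset of the centralizer of $b$, which has infinite index. By Neumann's lemma \cite{Ne}, a group is not covered by finitely many cosets of subgroups of infinite index. Hence the map is injective for some $q$. For a lift $g\in G$ of this element, we have $\nu(aga)=\nu(a)^2$.

(2) We use the Rudin--Shapiro recursion. Set $a_0=b_0=1$ and
\[
a_{n+1}=a_n+g_nb_n,\qquad b_{n+1}=a_n-g_nb_n,
\]
where $g_n\in G$ is chosen so that $\bar a_n$ and $\bar g_n\bar b_n$ have disjoint supports. This is possible since $Q$ is infinite. By induction, $\nu(a_n)=\nu(b_n)=2^{n/s}$ and $a_n^*a_n+b_n^*b_n=2^{n+1}$. Thus $\|a_n\|_2\leq2^{(n+1)/2}$, and $\nu(a_n)/\|a_n\|_2\to\infty$.
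\end{proof}

\begin{prp}\label{prp:orbit}
Assume that some orbit of $\calG$ is not discrete, and let $p\in[1,2)$. Then some self-adjoint element of $L^I(\calG)$ has nonreal spectrum on $\ell^p(\calG)$.
\end{prp}
\begin{proof}
Fix $s\in(p,2)$ and a unit $x$ that is not isolated in its orbit. Set $U_0=\calG^{(0)}$. Given an open neighborhood $U_{n-1}$ of $x$, choose an element of $\calG_x$ with range in $U_{n-1}\setminus\{x\}$. Choose an open bisection $C_n^1$ around it such that $U_n=\sou(C_n^1)$ and $\ran(C_n^1)$ are disjoint and relatively compact in $U_{n-1}$. Put $C_n^0=U_n$. For $w\in\{0,1\}^n$, set
\[
B_w=C_1^{w_1}C_2^{w_2}\cdots C_n^{w_n}.
\]
For fixed $n$, these are open bisections with source $U_n$ and pairwise disjoint ranges. Let $\gamma_w$ be the element of $B_w$ with source $x$. Since $\gamma_{w0}=\gamma_w$, the set $\Omega$ of all these elements is naturally identified with the set of finitely supported sequences in $\{0,1\}$.

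Choose $k_n\in C_c(U_n)$ with $0\leq k_n\leq1$ and $k_n=1$ on $U_{n+1}\cup\ran(C^1_{n+1})$. Define
\[
\iota_n\colon M_{2^n}\to C_c(\calG),\qquad
\iota_n(h)=\sum_{v,w\in\{0,1\}^n}h_{vw}\,1_{B_v}*k_n*1_{B_w^{-1}}.
\]
The bisections $B_w$ identify the operator $\lambda(\iota_n(h))$ on $\ell^2(\calG)$ with $(h\otimes k_n)\oplus0$, so $\|\iota_n(h)\|_2\leq\|h\|_{\Bdd(\ell^2)}$. If $h$ is a permutation matrix, then $\iota_n(h)$ is supported on a bisection, and $\|\iota_n(h)\|_I\leq1$. Finally, for $w\in\{0,1\}^n$ and every finite word $t$, the choice of $k_n$ gives
\[
\lambda(\iota_n(h))\delta_{\gamma_{wt}}=\sum_vh_{vw}\delta_{\gamma_{vt}}.
\]
Thus $\ell^s(\Omega)$ is invariant, and $\iota_n(h)$ acts on it as $h\otimes1$, with $h$ acting on the first $n$ coordinates.

Let $X$ be the closed subalgebra of $L^I(\calG)$ generated by the images of the maps $\iota_n$, and let $A$ be as in Proposition~\ref{prp:blowup}. For $a\in A$, let $\nu(a)$ be the norm of the restriction of $a$ to $\ell^s(\Omega)$. We verify the two conditions.

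(1) For $a$ in a dense subset of $A$, this restriction is $h\otimes1$ for some $n$ and some $h\in M_{2^n}$. Let $u\in M_{2^n}\otimes M_{2^n}=M_{2^{2n}}$ be the permutation matrix that exchanges the two factors, and set $y=\iota_{2n}(u)$. Since
\[
(h\otimes1)u(h\otimes1)=(h\otimes h)u,
\]
we have $\nu(a\lambda(y)a)\geq\|h\|_{\Bdd(\ell^s)}^2=\nu(a)^2$.

(2) A Hadamard matrix of size $2^n$ has norm $2^{n/2}$ on $\ell^2$, and norm at least $2^{n/s}$ on $\ell^s$.
\end{proof}

\section{Hermitian groups}

In this section, we prove Wiener's lemma for FC-hypercentral groups (Theorem~\ref{thm:radius}), and we complete the proof of Theorem~\ref{A}. We fix $p\in[1,2)$ until Theorem~\ref{thm:groups}.

\begin{pgr}[Induced norms]\label{pgr:induced}
Let $G$ be an amenable group, and let $N$ be a normal subgroup. Given a unitary representation $\tau$ of $N$ on a Hilbert space $\calK$, let $\Ind(\tau)$ be the Banach space of functions $\Xi\colon G\to\calK$ with $\Xi(tm)=\tau(m)^{-1}\Xi(t)$ for $t\in G$ and $m\in N$, and with
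\[
\|\Xi\|^p=\sum_{tN\in G/N}\|\Xi(t)\|^p<\infty.
\]
An element $a\in\CC G$ acts on this space by $(a*\Xi)(t)=\sum_ga(g)\Xi(g^{-1}t)$. We let $\|a\|_{[N]}$ be the supremum of the norms of these operators over all $\tau$.

By amenability, $\|a\|_{[G]}=\|a\|_2$. By the Marcinkiewicz--Zygmund theorem, an operator on $\ell^p$ extends with the same norm to functions with values in a Hilbert space. Hence $\|a\|_{[\{1\}]}=\|a\|_p$.

If $\sigma$ is a unitary representation of $G$ on $\calH$, then multiplying $\Xi(t)$ by $\sigma(t)$ identifies $\Ind(\sigma|_N)$ with the representation
\[
\pi_N=\lambda_{G/N}\otimes\sigma\quad\text{on}\quad\ell^p(G/N;\calH).
\]
Every unitary representation of $N$ is contained in the restriction of one of $G$. Taking a sufficiently large direct sum, we fix $\sigma$ such that $\|\pi_N(a)\|=\|a\|_{[N]}$ for all $N$ and all $a\in\CC G$.
\end{pgr}

We will use transference in the following form.

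\begin{lma}\label{lma:transference}
Let $G$ be amenable, let $M$ be a normal subgroup, and let $\tau$ be a unitary representation of $M$ on $\calK$. Let $a\in\CC G$ and $c\geq0$. Let $(\xi_i)_i$ be a net, where $\xi_i$ maps $G$ into the unit ball of a space $\ell^p(Y_i;\calK)$. Assume that
\[
\lim_i\|\xi_i(tm)-\tau(m)^{-1}\xi_i(t)\|=0
\quad\text{and}\quad
\liminf_i\|(a*\xi_i)(t)\|\geq c
\]
for all $t\in G$ and $m\in M$. Then $c\leq\|a\|_{[M]}$.
\end{lma}
\begin{proof}
Let $\Phi\subseteq G$ be a nonempty finite set whose elements are distinct modulo $M$. Let $\Psi$ be a set of representatives for the cosets in $\supp(a)^{-1}\Phi M$. Define $\Xi_i(tm)=\tau(m)^{-1}\xi_i(t)$ for $t\in\Psi$ and $m\in M$, and let $\Xi_i$ vanish outside $\Psi M$. Evaluating $\Xi_i$ at a point of $Y_i$ gives an element of $\Ind(\tau)$. Summing over $Y_i$, we get
\[
\sum_{t\in\Phi}\|(a*\Xi_i)(t)\|^p\leq\|a\|_{[M]}^p\,|\Psi|.
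\]
The first assumption shows that $\|(a*\Xi_i)(t)-(a*\xi_i)(t)\|\to0$ for $t\in\Phi$. Hence $c^p|\Phi|\leq\|a\|_{[M]}^p|\Psi|$. Since $G/M$ is amenable, for every $\varepsilon>0$ we can choose $\Phi$ with $|\Psi|\leq(1+\varepsilon)|\Phi|$.
\end{proof}

\begin{lma}\label{lma:norms}
Let $G$ be amenable, let $N\subseteq M$ be normal subgroups, and let $a\in\CC G$.
\begin{enumerate}
\item We have $\|a\|_{[M]}\leq\|a\|_{[N]}$. If $M/N$ is finite, then $\|a\|_{[N]}\leq|M/N|\,\|a\|_{[M]}$.
\item If $M$ is the union of a chain $(N_i)_i$ of normal subgroups of $G$, then $\|a\|_{[M]}=\inf_i\|a\|_{[N_i]}$.
\item Assume that $Z=M/N$ is finitely generated and abelian, with F{\o}lner sequence $(F_n)_n$. Let $\chi$ be a character of $Z$ whose orbit $O$ under conjugation by $G$ is finite, and set
\[
\mu_n^\chi=\frac1{|F_n|}\sum_{z\in F_n}\overline{\chi(z)}\,\lambda_{G/N}(z)\otimes1.
\]
Then $\inf_n\|\pi_N(a)\mu_n^\chi\|\leq|O|^{1/2}\|a\|_{[M]}$.
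\end{enumerate}
\end{lma}
\begin{proof}
Let $L$ be a normal subgroup, and let $(L_i)_i$ be a net of normal subgroups such that each element of $L$ eventually belongs to $L_i$. We claim that $\inf_i\|a\|_{[L_i]}\leq\|a\|_{[L]}$. Given $0\leq c<\inf_i\|a\|_{[L_i]}$, choose unit vectors $\zeta_i$ with $\|\pi_{L_i}(a)\zeta_i\|\geq c$, and set $\xi_i(t)=\pi_{L_i}(t^{-1})\zeta_i$. Then
\[
(a*\xi_i)(t)=\pi_{L_i}(t^{-1})\pi_{L_i}(a)\zeta_i,
\]
and $\xi_i(tm)=\sigma(m)^{-1}\xi_i(t)$ whenever $m\in L_i$. Lemma~\ref{lma:transference} gives $c\leq\|a\|_{[L]}$, which proves the claim. Applying it with $L=N$ and $L_i=M$ gives the first inequality in (1). Applying it with $L=M$ and $L_i=N_i$ then gives (2).

Assume that $M/N$ is finite. Let $\tau$ be a unitary representation of $N$, and let $\tau'$ be the unitary representation of $M$ induced from it. Sending $\Xi$ to $t\mapsto\Xi(t\,\cdot)|_M$ identifies $\Ind(\tau)$ equivariantly with $\Ind(\tau')$. This replaces an $\ell^p$-sum over $M/N$ by an $\ell^2$-sum, and the second inequality in (1) follows.

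To prove (3), write $\pi=\pi_N$, regard $\chi$ as a character of $M$, and set $\chi^t(m)=\chi(tmt^{-1})$. Let $0\leq c<\inf_n\|\pi(a)\mu_n^\chi\|$. Choose $\zeta_n$ in the image of the unit ball under $\mu_n^\chi$ with $\|\pi(a)\zeta_n\|\geq c$. The F{\o}lner condition gives
\begin{equation}\label{eq:eigen}
\|(\lambda_{G/N}(m)\otimes1)\zeta_n-\chi(m)\zeta_n\|\to0\qquad(m\in M).
\end{equation}
Let $\tau(m)=\bigoplus_{\psi\in O}\psi(m)\sigma(m)$ on $\calK=\ell^2(O;\calH)$, and define
\[
\xi_n(t)=\delta_{\chi^t}\otimes\pi(t^{-1})\zeta_n\in\ell^p(G/N;\calK).
\]
Using $\chi^{tm}=\chi^t$, and \eqref{eq:eigen} for $tm^{-1}t^{-1}$, we get $\|\xi_n(tm)-\tau(m)^{-1}\xi_n(t)\|\to0$. Summation over $O$ is an operator $\calK\to\calH$ of norm $|O|^{1/2}$, and it sends $(a*\xi_n)(t)$ to $\pi(t^{-1})\pi(a)\zeta_n$. Thus $\|(a*\xi_n)(t)\|\geq|O|^{-1/2}c$, and Lemma~\ref{lma:transference} applies.
\end{proof}

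\begin{pgr}[Simple modules]\label{pgr:simple}
Let $\calA$ be a unital Banach algebra, and let $\zeta$ be a spectral value of maximal modulus of an element $b\in\calA$. Then $\zeta-b$ is a noninvertible limit of invertible elements, so it is not left invertible. It therefore lies in a maximal left ideal $L$. The quotient $E=\calA/L$ is a simple, contractive Banach module, and $\xi=1+L$ is a nonzero vector with $b\xi=\zeta\xi$. By Schur's lemma and the Gelfand--Mazur theorem, the center of $\calA$ acts on $E$ by scalars.
\end{pgr}

\begin{thm}\label{thm:radius}
Let $G$ be an FC-hypercentral group. Then every $a\in\Fp(G)$ has spectral radius at most $\|a\|_2$. The same holds in $\Fps(G)$.
\end{thm}
\begin{proof}
The statement for $\Fps(G)$ follows by applying the one for $\Fp(G)$ to $a$ and $a^*$. The group $G$ is amenable by Paragraph~\ref{pgr:ICC}. By Lemma~\ref{lma:norms}, all the norms $\|\cdot\|_{[N]}$ are dominated by $\|\cdot\|_p$. They extend to submultiplicative seminorms on $\Fp(G)$, for which parts (1) and (2) of that lemma remain valid by density.

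Fix $a\in\Fp(G)$, and set
\[
\rho(N)=\lim_k\|a^k\|_{[N]}^{1/k}=\inf_k\|a^k\|_{[N]}^{1/k}.
\]
Exchanging two infima in Lemma~\ref{lma:norms}(2), we see that the family of normal subgroups $N$ with $\rho(N)=\rho(\{1\})$ is closed under unions of chains. Let $N$ be a maximal member. Since $\rho(G)\leq\|a\|_2$, it suffices to show that $N=G$.

Suppose that $Q=G/N$ is nontrivial. It is not ICC, so it has a normal subgroup $Z=M/N$ as in Paragraph~\ref{pgr:ICC}. We will show that $\rho(N)\leq\rho(M)$, contradicting maximality. If $Z$ is finite, this follows from Lemma~\ref{lma:norms}(1). Assume, therefore, that $Z$ is finitely generated and abelian, with centralizer of finite index.

Let $\calA$ be the closed algebra of operators on $\ell^p(Q;\calH)$ generated by $\pi_N(G)$ and $\lambda_Q(Z)\otimes1$. We identify $Z$ with the latter group. By Paragraph~\ref{pgr:simple}, there are a simple $\calA$-module $E$ and a nonzero vector $\xi\in E$ with $\pi_N(a)\xi=\zeta\xi$, where $|\zeta|=\rho(N)$.

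Let $z\in Z$, and let $z_1,\dots,z_l$ be its conjugates in $Q$. The coefficients of the polynomial $\prod_j(T-z_j)$ are central in $\calA$, so they act on $E$ by scalars. Thus the action of $z$ satisfies a monic polynomial equation over $\CC$. Its positive and negative powers are bounded, so it is diagonalizable, with finitely many eigenvalues, all in $\TT$. Since $Z$ is finitely generated and abelian, we can write $\xi$ as a finite sum $\sum_\chi\xi_\chi$, where $Z$ acts on $\xi_\chi$ through the character $\chi$.

We have $\mu_n^\chi\xi_\chi=\xi_\chi$ for all $n$. By Lemma~\ref{lma:norms}(3), there is a constant $C'$ such that
\[
\|\pi_N(b)\xi\|\leq\sum_\chi\inf_n\|\pi_N(b)\mu_n^\chi\|\,\|\xi_\chi\|\leq C'\|b\|_{[M]}
\]
for all $b\in\CC G$. The inequality between the outer terms extends to $\Fp(G)$ by continuity. Taking $b=a^k$, we get $|\zeta|^k\|\xi\|\leq C'\|a^k\|_{[M]}$ for all $k$. Hence $\rho(N)\leq\rho(M)$.
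\end{proof}

The same argument applies with operator coefficients.

\begin{prp}\label{prp:rigid}
Let $G$ be FC-hypercentral, and let $B$ be a $\mathrm C^*$-algebra. Then $\ell^1(G)\widehat\otimes B=\ell^1(G;B)$ is Hermitian.
\end{prp}
\begin{proof}
We may assume that $B$ is unital, since $\ell^1(G;B)$ is an ideal in the corresponding algebra for the unitization. Set $B'=C^*_\lambda(G)\otimes_{\min}B$. For a normal subgroup $N$, consider the contractive homomorphism
\[
\pi_N\colon\ell^1(G;B)\to\ell^1(G/N;B'),\qquad
\pi_N(a)(q)=\sum_{g\in q}\lambda(g)\otimes a(g),
\]
and now let $\|a\|_{[N]}$ denote $\|\pi_N(a)\|$. This is the norm of $\ell^1(G;B)$ for $N=\{1\}$, and the norm of $B'$ for $N=G$.

We check the three statements of Lemma~\ref{lma:norms} for finitely supported $a$. Part~(1) follows from the triangle inequality and from the fact that restriction to a coset of a subgroup is contractive on $B'$. In (2), the norms are eventually equal. In (3), we regard $Z$ as a subgroup of the invertible elements of $\ell^1(G/N;B')$. The F{\o}lner condition gives
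\[
\lim_n\|\pi_N(a)\mu_n^\chi\|
=\sum_{tM\in G/M}\Big\|\sum_{m\in M}\chi(m)\lambda(m)\otimes a(tm)\Big\|
=\|a\|_{[M]},
\]
where the second equality holds because multiplication by $\chi$ defines an automorphism of $C^*_\lambda(M)$.

The proof of Theorem~\ref{thm:radius} now applies verbatim with $\calA=\ell^1(G/N;B')$. It shows that every $a\in\ell^1(G;B)$ has spectral radius at most $\|a\|_{B'}$. We conclude by Lemma~\ref{lma:invariance}.
\end{proof}

\begin{thm}\label{thm:groups}
Let $G$ be a discrete group, and let $p\in[1,\infty)\setminus\{2\}$. Then the four conditions of Theorem~\ref{A} are equivalent. They hold if and only if $\spec_p(h)\subseteq\RR$ for all self-adjoint $h\in\ell^1(G)$, and if and only if $\Fps(G)$ is spectrally invariant in $C^*_\lambda(G)$. For finitely generated $G$, they hold if and only if $G$ is virtually nilpotent.
\end{thm}
\begin{proof}
We may assume that $p<2$. If $G$ is FC-hypercentral, then $\Fps(G)$ is spectrally invariant in $C^*_\lambda(G)$ by Theorem~\ref{thm:radius} and Lemma~\ref{lma:invariance}. This gives condition~(2) of Theorem~\ref{A}, while Proposition~\ref{prp:rigid} gives (3) and (1). Each of these three conditions implies that $\spec_p(h)$ is real for all self-adjoint $h\in\ell^1(G)$. By Proposition~\ref{prp:ICC}, this in turn forces $G$ to be FC-hypercentral.

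Finally, a finitely generated group is FC-hypercentral if and only if it is virtually nilpotent, by \cite{DM,Mc}.
\end{proof}

\section{Hermitian groupoids}

In this section, we prove Theorem~\ref{B}. When the orbits are discrete, we show that every simple module over $\Fps(\calG)$ has a corner on which an isotropy group acts. Lemma~\ref{lma:local} provides the norm estimate needed to apply Theorem~\ref{thm:radius} to this action.

\begin{pgr}[Restriction to an isotropy group]\label{pgr:isotropy}
Let $x$ be a unit, and set $G=\calG_x^x$. For $f\in C_c(\calG)$, the compression of $\lambda(f)$ to $\ell^p(G)$ is convolution by $f|_G\in\CC G$. Thus $f\mapsto f|_G$ is contractive for $\|\cdot\|_{p,*}$ and for $\|\cdot\|_2$.

A \emph{lift} of $g\in G$ is a function $u_g\in C_c(\calG)$ with values in $[0,1]$ that is supported in an open bisection and is equal to one near $g$. It satisfies $\|u_g\|_I=1$ and $u_g|_G=\delta_g$. Further, $u_g^*$ is a lift of $g^{-1}$, and $u_gu_h$ is a lift of $gh$. Any two lifts of $g$ agree on $\sou^{-1}(U)$ for some neighborhood $U$ of $x$.
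\end{pgr}

\begin{lma}\label{lma:local}
Let $p\in[1,2)$, and assume that $G=\calG_x^x$ is amenable. Choose lifts $(u_g)_{g\in G}$, let $b\in\CC G$, and set $f=\sum_gb(g)u_g$. Let $(k_i)_i$ be a net in $C_c(\calG^{(0)})$ with $0\leq k_i\leq1$ whose supports shrink to $\{x\}$. Then
\[
\limsup_i\|k_ifk_i\|_{p,*}\leq\|b\|_{p,*}.
\]
\end{lma}
\begin{proof}
It suffices to prove that $\limsup_i\|fk_i\|_p\leq\|b\|_p$, since the same argument applies to $f^*$ and $b^*$. Let $0\leq c<\limsup_i\|fk_i\|_p$. After passing to a subnet, choose unit vectors $\zeta_i\in\ell^p(\calG)$ with $\|\lambda(fk_i)\zeta_i\|_{\ell^p}\geq c$. Set $\xi_i(t)=\lambda(u_{t^{-1}}k_i)\zeta_i$ for $t\in G$.

For fixed $t$ and all sufficiently large $i$, the properties of lifts give
\[
(b*\xi_i)(t)=\lambda(u_{t^{-1}}fk_i)\zeta_i
\quad\text{and}\quad
u_tu_{t^{-1}}fk_i=fk_i.
\]
Since $\lambda(u_t)$ is contractive, it follows that $\|(b*\xi_i)(t)\|_{\ell^p}\geq c$. Lemma~\ref{lma:transference}, applied with the trivial normal subgroup, gives $c\leq\|b\|_p$.
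\end{proof}

\begin{prp}\label{prp:groupoidRadius}
Let $p\in[1,2)$. Assume that $\calG$ is second countable, that its orbits are discrete, and that its isotropy groups are FC-hypercentral. Then every $a\in\Fps(\calG)$ has spectral radius at most $\|a\|_2$.
\end{prp}
\begin{proof}
Set $A=\Fps(\calG)$, and suppose that the conclusion fails. Apply Paragraph~\ref{pgr:simple} to the unitization of $A$ and rescale. We obtain $a\in A$ with $\|a\|_2<1$, a simple, contractive Banach module $E$, and a nonzero vector $\xi\in E$ with $a\xi=\xi$. Since $A$ acts nontrivially, we have $A\eta=E$ for every nonzero $\eta\in E$.

Let $W$ be the union of all open sets $U\subseteq\calG^{(0)}$ with $C_c(U)E=0$. Partitions of unity show that $C_c(W)E=0$. If $B$ is an open bisection with $\sou(B)\subseteq W$, then $C_c(B)$ acts as zero. Every positive element of $C_c(\ran(B))$ has the form $ff^*$ with $f\in C_c(B)$, so $\ran(B)\subseteq W$. Hence $F=\calG^{(0)}\setminus W$ is closed and invariant.

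A function $f\in C_c(\calG)$ that vanishes on $\sou^{-1}(F)$ is an $I$-norm limit of functions $fk$ with $k\in C_c(W)$. Therefore:
\begin{equation}\label{eq:support}
\text{the action of $f\in C_c(\calG)$ on $E$ depends only on $f|_{\sou^{-1}(F)}$.}
\end{equation}
In particular, $F$ is nonempty.

\medskip
\textbf{Claim 1:} \emph{$F$ has an isolated point.}
Let $U,V\subseteq\calG^{(0)}$ be open sets that meet $F$. Choose $h\in C_c(U)$ and $k\in C_c(V)$ that act nontrivially. Then $hAkE=hE\neq0$, so $hfk$ acts nontrivially for some $f\in C_c(\calG)$. By \eqref{eq:support}, some element of $\calG$ has source in $V\cap F$ and range in $U$.

Thus the points of $F$ whose orbit meets $U$ form a dense, open subset of $F$. By second countability and Baire's theorem, some $x\in F$ has dense orbit in $F$. This point is isolated in its orbit, and hence also in $F$.

\medskip
Choose an open set $U$ with $U\cap F=\{x\}$, and set $G=\calG_x^x$. By \eqref{eq:support}, all functions $k\in C_c(U)$ with $k(x)=1$ act as the same idempotent $e$. It is nonzero because $x\notin W$.

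\medskip
\textbf{Claim 2:} \emph{There is a contractive homomorphism $\theta\colon\Fps(G)\to\Bdd(eE)$ such that $\theta(b|_G)=ebe$ on $eE$ for all $b\in A$.}
For $f\in C_c(\calG)$ and $k$ as above, the restriction of $kfk$ to $\sou^{-1}(F)$ is $f|_G$, extended by zero. By \eqref{eq:support}, the formula therefore defines a linear map on $\CC G$. It is multiplicative because $(fkf')|_G=f|_G*f'|_G$. Letting the support of $k$ shrink to $\{x\}$, we see from Lemma~\ref{lma:local} that it is contractive. The claim follows by continuity.

\medskip
Let $\eta\in eE$ be nonzero, and choose $u,w\in A$ with $u\xi=\eta$ and $w\eta=\xi$. For every $n$, the element $b=ua^nw$ satisfies $b\eta=\eta$. Choose $n$ so large that $\|b\|_2<1$. By Claim~2, the spectral radius of $b|_G$ in $\Fps(G)$ is at least one. On the other hand, $\|b|_G\|_2\leq\|b\|_2<1$. This contradicts Theorem~\ref{thm:radius}.
\end{proof}

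\begin{thm}\label{thm:groupoids}
Let $\calG$ be a second countable, Hausdorff, \'etale groupoid, and let $p\in[1,\infty)\setminus\{2\}$. Then the four conditions of Theorem~\ref{B} are equivalent. They hold if and only if $\spec_p(h)\subseteq\RR$ for every self-adjoint $h\in L^I(\calG)$.
\end{thm}
\begin{proof}
We may assume that $p<2$. By Proposition~\ref{prp:groupoidRadius} and Lemma~\ref{lma:invariance}, condition~(4) implies (3), which implies (2). The case $p=1$ shows that (4) also implies (1). Each of (1) and (2) implies that $\spec_p(h)$ is real for all self-adjoint $h\in L^I(\calG)$.

Assume this last condition. By Proposition~\ref{prp:orbit}, all orbits are discrete. Let $x$ be a unit, and set $G=\calG_x^x$. Choose $k\in C_c(\calG^{(0)})$ with $0\leq k\leq1$ and $k(x)=1$ that vanishes on the rest of the orbit of $x$. On $\ell^p(\calG_x)$, it acts as the coordinate projection onto $\ell^p(G)$.

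Given a self-adjoint element $b\in\ell^1(G)$, choose lifts as in Paragraph~\ref{pgr:isotropy}, and set
\[
f=\sum_{g\in G}b(g)\,ku_gk\in L^I(\calG)
\quad\text{and}\quad
h=\tfrac12(f+f^*).
\]
Then $h$ acts on the direct summand $\ell^p(\calG_x)$ of $\ell^p(\calG)$ as $\lambda(b)\oplus0$. Hence $\spec_p(b)\subseteq\spec_p(h)\subseteq\RR$. By Proposition~\ref{prp:ICC}, the group $G$ is FC-hypercentral. This proves (4).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AO} A.~Austad and E.~Ortega, \emph{Groupoids and Hermitian Banach $*$-algebras}, Internat. J. Math. \textbf{33} (2022).

\bibitem{Ba} B.~A.~Barnes, \emph{When is the spectrum of a convolution operator on $L^p$ independent of $p$?}, Proc. Edinburgh Math. Soc. \textbf{33} (1990).

\bibitem{BP} S.~Bochner and R.~S.~Phillips, \emph{Absolutely convergent Fourier expansions for non-commutative normed rings}, Ann. of Math. \textbf{43} (1942).

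\bibitem{CW} R.~R.~Coifman and G.~Weiss, \emph{Transference methods in analysis}, CBMS Regional Conference Series in Mathematics 31, Amer. Math. Soc., 1977.

\bibitem{DM} A.~M.~Duguid and D.~H.~McLain, \emph{FC-nilpotent and FC-soluble groups}, Proc. Cambridge Philos. Soc. \textbf{52} (1956).

\bibitem{FRW} J.~B.~Fountain, R.~W.~Ramsay and J.~H.~Williamson, \emph{Functions of measures on compact groups}, Proc. Roy. Irish Acad. Sect. A \textbf{76} (1976).

\bibitem{FHTV} J.~Frisch, Y.~Hartman, O.~Tamuz and P.~Vahidi Ferdowsi, \emph{Choquet--Deny groups and the infinite conjugacy class property}, Ann. of Math. \textbf{190} (2019).

\bibitem{GPT} E.~Gardella, M.~Palmstr{\o}m and H.~Thiel, \emph{Rigidity of pseudofunction algebras of ample groupoids}, arXiv preprint, June 2025.

\bibitem{Gl} J.~Glimm, \emph{Locally compact transformation groups}, Trans. Amer. Math. Soc. \textbf{101} (1961).

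\bibitem{H1} A.~Hulanicki, \emph{On the spectral radius of hermitian elements in group algebras}, Pacific J. Math. \textbf{18} (1966).

\bibitem{H2} A.~Hulanicki, \emph{On symmetry of group algebras of discrete nilpotent groups}, Studia Math. \textbf{35} (1970).

\bibitem{Je} J.~W.~Jenkins, \emph{Symmetry and nonsymmetry in the group algebras of discrete groups}, Pacific J. Math. \textbf{32} (1970).

\bibitem{LP} H.~Leptin and D.~Poguntke, \emph{Symmetry and nonsymmetry for locally compact groups}, J. Funct. Anal. \textbf{33} (1979).

\bibitem{Lo} V.~Losert, \emph{On the structure of groups with polynomial growth II}, J. London Math. Soc. \textbf{63} (2001).

\bibitem{Mc} D.~H.~McLain, \emph{Remarks on the upper central series of a group}, Proc. Glasgow Math. Assoc. \textbf{3} (1956).

\bibitem{Ne} B.~H.~Neumann, \emph{Groups covered by permutable subsets}, J. London Math. Soc. \textbf{29} (1954).

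\bibitem{Pa} R.~Palma, \emph{On the growth of Hermitian groups}, Groups Geom. Dyn. \textbf{9} (2015).

\bibitem{SW} E.~Samei and M.~Wiersma, \emph{Quasi-Hermitian locally compact groups are amenable}, Adv. Math. \textbf{359} (2020).

\bibitem{Te} R.~Tessera, \emph{The inclusion of the Schur algebra in $B(\ell^2)$ is not inverse-closed}, Monatsh. Math. \textbf{164} (2011).

\bibitem{Ver} R.~Vershynin, \emph{High-dimensional probability}, Cambridge University Press, 2018.

\bibitem{Ves} E.~Vesentini, \emph{On the subharmonicity of the spectral radius}, Boll. Un. Mat. Ital. (4) \textbf{1} (1968).

\bibitem{Wi} G.~A.~Willis, \emph{Ultraprime group algebras}, Proc. Centre Math. Anal. Austral. Nat. Univ. \textbf{21} (1989).

\end{thebibliography}

\end{document}
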